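\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rW}{\mathrm{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title{The exact regularity of the Anosov splitting in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

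\begin{abstract}
We determine the Besov, Sobolev and H\"older regularity of the weak stable bundle of every transitive smooth Anosov flow on a closed three-manifold. Either the bundle is smooth, or its critical space is $\rB^{1+\kappa(p)}_{p,\infty}$ on every open set, where $\kappa(p)$ is given by a formula in terms of entropy and Lyapunov exponents. The strong stable bundle is either $\rC^1$ or has exactly one derivative less. We assume neither an invariant volume nor genericity. As $\kappa(1)=1$, the Zygmund regularity and rigidity theorems of Hurder--Katok and Foulon--Hasselblatt extend to dissipative flows once smoothness is measured in $\rL^1$. In particular, a weak bundle of class $\rW^{2,1}$ is smooth.
\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

\noindent This paper computes the regularity of the invariant bundles of three-dimensional Anosov flows and locates the precise threshold at which they become rigid. Let $\varphi^t$ be a $\rC^\infty$ Anosov flow with generator $X$ on a closed connected three-manifold $M$, and let
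\begin{align*}
 TM=E^s\oplus\IR X\oplus E^u,\qquad E^{cs}\coloneqq E^s\oplus\IR X .
\end{align*}
Although the flow is smooth, these bundles usually are not. The strong stable bundle $E^s$ is H\"older continuous and the weak stable bundle $E^{cs}$ has H\"older continuous first derivatives \cites{HPS,Has94}. How much more can be said is a classical question, since the smoothness of the splitting is the starting point of many rigidity theorems.

For \emph{conservative} flows, that is, flows preserving a smooth volume, the H\"older theory is complete. Hurder and Katok \cite{HK} proved that the first derivatives of $E^{cs}$ are in the Zygmund class, and that $E^{cs}$ is smooth as soon as they are in the little Zygmund class. Foulon and Hasselblatt \cite{FoH} obtained the analogous theorem, with one derivative less, for $E^s\oplus E^u$.

Most Anosov flows are not conservative, however; we call them \emph{dissipative}. For them the ratio between contraction and expansion changes from one orbit to another. Hasselblatt proved H\"older regularity up to a bunching exponent \cite{Has94} and smoothness above a higher exponent \cite{Has92}. Optimality of the bunching exponent is known in generic situations \cites{Has94,HW}. Ghys \cite{Ghys} classified the flows whose two weak bundles are $\rC^2$. The Sobolev scale was considered by de la Llave \cite{dlL} and by Guillarmou and de Poyferr\'e \cite{GdP}. The latter prove Sobolev regularity of the bundles, and they show that $\rH^\beta$-regularity implies smoothness if $\beta$ exceeds a number $\beta_0$, with $\beta_0=2$ for conservative flows in dimension three. In general their thresholds depend on extremal expansion rates, which leaves a gap between regularity and rigidity. To our knowledge, the following question was open:
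\medskip
\begin{itemize}
 \item \textit{What is the Sobolev regularity of the splitting of a given dissipative flow, and how much of it forces smoothness}?
\end{itemize}
\medskip
A scaling argument suggests the answer. Write $\lambda^{(t)}$ and $\sigma^{(t)}$ for the norms of $D\varphi^t$ on $E^u$ and $E^s$. The ball $B(x,\rho)$ is stretched to unit size at a time $t$ with $\lambda^{(t)}(x)\simeq1/\rho$, and pulling back a plane field from that time shrinks its slope by the factor $\sigma^{(t)}/\lambda^{(t)}$. One therefore expects that on $B(x,\rho)$ the bundle $E^{cs}$ differs from a polynomial by about $\rho\,\sigma^{(t)}(x)$, unless cancellations occur. Our first main result, Theorem~\ref{thm: pointwise}, says that for transitive flows they never do: if $E^{cs}$ is not smooth, then this is the exact order of the error at \emph{every} point and \emph{every} small scale.

The $\rL^p$-norm of the error is governed by the number
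\begin{align}
\label{eq: kappa}
 \kappa(p)\coloneqq\inf_\mu\frac{\chi_s(\mu)+\frac1p\big(\chi_u(\mu)-h(\mu)\big)}{\chi_u(\mu)}\qquad(1\le p\le\infty).
\end{align}
Here $\mu$ ranges over the invariant probability measures, $h(\mu)$ is the entropy, and $\chi_u(\mu)>0>-\chi_s(\mu)$ are the mean Lyapunov exponents. Our second main result, Theorem~\ref{thm: Besov}, states that for a transitive flow either $E^{cs}$ is $\rC^\infty$, or
\begin{align*}
 E^{cs}\in\rB^\beta_{p,q}\quad\Longleftrightarrow\quad\beta<1+\kappa(p),\ \text{ or }\ \beta=1+\kappa(p)\text{ and }q=\infty,
\end{align*}
on each non-empty open set and for all $1\le p\le\infty$, $0<q\le\infty$. Likewise, either $E^s$ is $\rC^1$, or the same equivalence holds for $E^s$ with $\kappa(p)$ in place of $1+\kappa(p)$. Reversing time gives the results for the unstable bundles.

\subsection{Consequences for rigidity}

The regularity and rigidity thresholds thus coincide. For instance, a non-smooth weak stable bundle belongs to $\rH^\beta$ if and only if $\beta<1+\kappa(2)$. For dissipative flows this number lies strictly between $3/2$ and $2$, and it is strictly larger than the H\"older exponent $1+\kappa(\infty)$. So it cannot be read off from the H\"older theory. Since these exponents vary with the flow, one may also ask:
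\medskip
\begin{itemize}
 \item \textit{Do the theorems of Hurder--Katok and Foulon--Hasselblatt have counterparts that hold for all transitive flows}?
\end{itemize}
\medskip
They do, because $\kappa(1)=1$ for every flow. By Corollary~\ref{cor: rigidity}, $E^{cs}$ always lies in the integrated Zygmund class $\rB^2_{1,\infty}$, and it is smooth once it is $\rW^{2,1}$ on some open set. Similarly, if $E^s\oplus E^u$ is $\rW^{1,1}$ on some open set, then the flow is contact or a suspension with constant roof. For conservative flows $\kappa\equiv1$, and $p=\infty$ gives back the Zygmund regularity of \cites{HK,FoH}.

We do not determine the regularity of $E^s$ in the exceptional case where it is $\rC^1$. The classification of such flows is an open question of Gogolev, Leguil and Rodriguez Hertz \cite{GLR}.

\subsection{Roadmap and methods}

The proof has three parts, which occupy Sections~\ref{sec: approx}, \ref{sec: pointwise} and~\ref{sec: Besov}.

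\subsubsection*{Approximation of the stable bundles}
We use the classical construction of $E^s$ as a limit of pulled-back smooth line fields. The increments satisfy derivative bounds with the \emph{local} expansion rates. Cutting the resulting series at an index that depends on the point and on the scale gives the upper bound for the error.

\subsubsection*{Pointwise regularity}
If the error is too small along a sequence of balls, then we blow these balls up by the flow and find an unstable segment on which the bundle is smooth. Transitivity and Journ\'e's lemma \cite{Journe} spread this over $M$. The alternative between smoothness and roughness everywhere has a long history for Weierstrass-type functions and invariant graphs; see for example \cite{KMY}. Related alternatives for invariant bundles appear in the templates of Tsujii and Zhang \cite{TZ}, in the criterion for $\rC^1$-smoothness of $E^s$ in \cite{GLR}, and in the H\"older and Lipschitz rigidity results of \cites{XZ,LXZ}. On the propagation of smoothness along unstable leaves, see also \cite{LP}. What we need here is a two-sided estimate without any loss in the exponent.

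\subsubsection*{Besov regularity}
We integrate the pointwise estimate with the help of Gibbs measures, in the spirit of Jaffard's computation for self-similar functions \cite{Jaffard}. A lower bound for the error only produces a large local mean \emph{somewhere} in a Whitney box. We therefore use the description of Besov spaces by Whitney averages due to Auscher, Bechtel and Haardt \cite{ABH}, in which the averages may be taken to be suprema.

\subsection{Notation}
We fix a Riemannian metric on $M$ with distance $d$, and $|A|$ is the volume of a set $A$. For a function $g$ on a Euclidean ball and $m\in\IN$ we put
\begin{align*}
 \osc_m(g;x,\rho)\coloneqq\inf_{\deg P<m}\ \sup_{B(x,\rho)}|g-P|,
\end{align*}
where $P$ runs over polynomials. The symbols $\rB^\beta_{p,q}$ and $\rH^{\beta,p}$ denote the inhomogeneous Besov and Bessel potential spaces \cite{Triebel}, and $\rH^\beta=\rH^{\beta,2}$. Constants implicit in $\lesssim$ and $\simeq$ may depend on the flow, on the order of differentiation and on fixed auxiliary choices, but never on the point $x$, the scale $\rho$ or the number of iterates $n$. Standard facts on Anosov flows are taken from \cites{FH,HPS}.

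\section{Approximation of the stable bundles}
\label{sec: approx}

\noindent We describe the stable bundles by two scalar functions and estimate their oscillation from above. Transitivity is not needed in this section.

\subsection{Definitions and basic properties}

After passing to a connected finite cover, $E^s$ and $E^u$ are spanned by continuous unit vector fields $e_s$ and $e_u$. This changes neither the local regularity of the bundles nor $\kappa$. It also preserves transitivity, which is equivalent to the density of closed orbits. Then
\begin{align*}
 D\varphi^te_u=\lambda^{(t)}\,e_u\circ\varphi^t,\qquad D\varphi^te_s=\sigma^{(t)}\,e_s\circ\varphi^t .
\end{align*}
Fix $T>0$ such that $\lambda\coloneqq\lambda^{(T)}\ge2$ and $\sigma\coloneqq\sigma^{(T)}\le\frac12$ on $M$. Put $f\coloneqq\varphi^T$, $\lambda_n\coloneqq\lambda^{(nT)}$ and $\sigma_n\coloneqq\sigma^{(nT)}$. We also fix $\eta\in(0,1)$, $N\in\IN$ and an even integer $m$ with
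\begin{align}
\label{eq: eta N}
 \lambda^{-N}\le\sigma\le\lambda^{-\eta}\quad\text{on $M$},\qquad m\ge N+2 .
\end{align}

Choose smooth vector fields $S$ and $U$ uniformly close to $e_s$ and $e_u$. Then $(X,S,U)$ and $(X,S,e_u)$ are frames. Let $(X^*,S^*,U^*)$ be dual to the first one, let $A_n$ be the matrix of $Df^n$ in this frame, and set $J_n\coloneqq\det A_n$ and $u_n\coloneqq U^*(Df^nU)$. If $U=b_ue_u+b_se_s+b_0X$, then
\begin{align*}
 u_n=b_u\lambda_n\,U^*(e_u)\circ f^n+b_s\sigma_n\,U^*(e_s)\circ f^n .
\end{align*}
So, if the approximation is good enough, we have for all $n\ge0$
\begin{align}
\label{eq: sizes}
 \tfrac12\lambda_n\le u_n\le2\lambda_n,\qquad\|A_n\|\lesssim\lambda_n,\qquad J_n\simeq\lambda_n\sigma_n .
\end{align}

\begin{definition}[Slopes]
The continuous functions $v_0,v_1$ on $M$ are defined by
\begin{align*}
 E^s=\IR\,(S+v_1U+v_0X).
\end{align*}
We say that $E^{cs}$ belongs to a function space on an open set $V$ if $v_1$ does, and that $E^s$ belongs to it if $v_0$ and $v_1$ do. Membership is always meant locally, that is, after multiplication by any smooth cutoff function supported in a chart in $V$.
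\end{definition}

Another frame leads to slopes that are smooth functions of the base point and the old slopes. Smooth functions act on $\rB^\beta_{p,q}\cap\rL^\infty$ for $\beta>0$ and $p\ge1$ \cite{RS}, so the definition is intrinsic. The same is true for the other spaces that we use.

Let $\pi^t$ be the motion at unit speed along the unstable leaves in the direction $e_u$, and let $\partial$ be the derivative along $\pi^t$. Denote by $\rC^\infty_u$ the algebra of functions $g$ for which all $\partial^kg$, $k\ge0$, exist and are continuous on $M$. The unstable leaves are smooth, with jets depending continuously on the point. Hence $\rC^\infty_u$ contains all smooth functions, the coefficients of $e_u$, and $\lambda^{(t)}$.

Given positive functions $w_n$ on $M$, we write $g_n=\cO(w_n)$ if
\begin{align*}
 |\nabla^kg_n(x)|\le C_k\,w_n(x)\lambda_n(x)^k\qquad(k,n\ge0,\ x\in M),
\end{align*}
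where $\nabla^k$ stands for any product of $k$ of the fields $X,S,U$. These bounds multiply. Moreover, $g_n=\cO(w_n)$ and $|g_n|\gtrsim w_n$ imply $1/g_n=\cO(1/w_n)$.

\begin{lemma}
\label{lem: derivatives}
Let $g$ and $a>0$ be smooth functions, and put $a_n\coloneqq\prod_{i<n}a\circ f^i$. Then
\begin{align*}
 g\circ f^n=\cO(1),\qquad a_n=\cO(a_n),\qquad A_n=\cO(\lambda_n).
\end{align*}
If $g,a\in\rC^\infty_u$, then the first two bounds hold with $\partial$ in place of $\nabla$.
\end{lemma}

\begin{proof}
Assume that the first bound is known up to order $k$ for every $g$, which is trivial if $k=0$. Apply $k$ vector fields to the product $A_n=(A_1\circ f^{n-1})\cdots A_1$. Leibniz' rule gives a sum over $(i_1,\dots,i_k)\in\{0,\dots,n-1\}^k$, where $i_l$ labels the factor hit by the $l$-th field. In each term the differentiated factors contribute at most a constant times $\lambda_{i_1}\cdots\lambda_{i_k}$. The other factors form at most $k+1$ blocks $A_l\circ f^i$, and by \eqref{eq: sizes} the product of their norms is $\lesssim\lambda_n$. Since $\sum_{i<n}\lambda_i\le\lambda_n$, we get $|\nabla^kA_n|\lesssim\lambda_n^{k+1}$. The same computation gives $|\nabla^ka_n|\lesssim a_n\lambda_n^k$, because $a$ is bounded from below. The identity $\nabla(g\circ f^n)=((\nabla g)\circ f^n)A_n$ now yields the first bound at order $k+1$.

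Along unstable leaves we have $\partial(g\circ f^n)=\lambda_n\,(\partial g)\circ f^n$, and the induction works with $\lambda_n$ in place of $A_n$.
\end{proof}

In particular $u_n=\cO(\lambda_n)$, so the functions $1/u_n$ have a common Lipschitz constant $L\ge1$. Let $\varepsilon_0\coloneqq1/(4L)$. For $0<\rho\le\varepsilon_0$ we define
\begin{align*}
 n(x,\rho)\coloneqq\max\{n\ge0:\rho\lambda_n(x)\le\varepsilon_0\},\qquad w(x,\rho)\coloneqq\sigma_{n(x,\rho)}(x).
\end{align*}
Note that $\lambda_{n(x,\rho)}(x)\simeq1/\rho$. Conversely, $\lambda_n(x)\simeq1/\rho$ implies $|n-n(x,\rho)|\lesssim1$.

\begin{lemma}
\label{lem: distortion}
Fix $A\ge1$. If $d(x,y)\le A\rho$ and $n\le n(x,\rho)$, then
\begin{align*}
 \lambda_n(y)\simeq\lambda_n(x),\qquad\sigma_n(y)\simeq\sigma_n(x),\qquad w(y,\rho)\simeq w(x,\rho).
\end{align*}
Furthermore, for $0<\delta\le1$,
\begin{align}
\label{eq: doubling}
 \delta^Nw(x,\rho)\lesssim w(x,\delta\rho)\lesssim\delta^\eta w(x,\rho),\qquad\rho^N\lesssim w(x,\rho)\lesssim\rho^\eta .
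\end{align}
\end{lemma}

\begin{proof}
Replacing $\rho$ by $A\rho$ changes $n(x,\rho)$ by a bounded amount, so we may take $A=1$. Then
\begin{align*}
 \Big|\frac1{u_n(y)}-\frac1{u_n(x)}\Big|\le L\rho\le\frac1{4\lambda_n(x)}\le\frac1{2u_n(x)},
\end{align*}
which proves the claim for $\lambda_n$. By Lemma~\ref{lem: derivatives} it follows that $|\nabla\log J_n|\lesssim\lambda_n\lesssim1/\rho$ on the ball. Hence $J_n(y)\simeq J_n(x)$, and \eqref{eq: sizes} gives the claim for $\sigma_n$. Taking $n=n(x,\rho)$, we find $|n(y,\rho)-n|\lesssim1$ and thus the claim for $w$. Finally, with $k=n(x,\delta\rho)-n$ we have $\lambda_k(f^nx)\simeq1/\delta$ and $w(x,\delta\rho)=\sigma_k(f^nx)w(x,\rho)$. So \eqref{eq: doubling} follows from \eqref{eq: eta N}.
\end{proof}

\subsection{Upper bounds for the oscillation}

\begin{lemma}
\label{lem: series}
For $j\in\{0,1\}$ we have $v_j=\sum_{n\ge0}d_{j,n}$ with smooth functions $d_{j,n}=\cO(\sigma_n\lambda_n^{-j})$.
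\end{lemma}

\begin{proof}
Since $u_n\ne0$, there is a unique vector field $Y_n=S+v_{1,n}U+v_{0,n}X$ such that $Df^nY_n=c_n\,S\circ f^n$ for some function $c_n$. The frame $(X,Y_n,U)$ has determinant $1$ and its image has determinant $c_nu_n$. Therefore $c_n=J_n/u_n=\cO(\sigma_n)$. The components of $Y_n=c_nDf^{-n}(S\circ f^n)$ along $X$ and $e_u$ are $\lesssim\sigma_n$. Consequently $v_{j,n}\to v_j$, while $v_{j,0}=0$.

Put $d_{j,n}\coloneqq v_{j,n+1}-v_{j,n}$, $g_1\coloneqq U^*(DfS)$ and $g_0\coloneqq X^*(DfS)$. We apply $Df^{n+1}$ to $Y_{n+1}-Y_n=d_{1,n}U+d_{0,n}X$ and read off the components along $U$ and $X$. This gives
\begin{align*}
 d_{1,n}=-\frac{c_n}{u_{n+1}}\,g_1\circ f^n,\qquad d_{0,n}=-c_n\,g_0\circ f^n-X^*(Df^{n+1}U)\,d_{1,n}.
\end{align*}
The claim follows from Lemma~\ref{lem: derivatives}, as $\lambda_{n+1}\simeq\lambda_n$.
\end{proof}

From now on, oscillations are computed in a fixed but arbitrary chart, for $x$ in a compact subset of it and for small $\rho$.

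\begin{proposition}
\label{prop: upper}
Let $j\in\{0,1\}$. Then $v_j\in\rC^{j+\eta}(M)$, and for every smooth function $\chi$,
\begin{align*}
 \osc_m(\chi v_j;x,\rho)\lesssim\rho^jw(x,\rho).
\end{align*}
\end{proposition}

\begin{proof}
Let $n=n(x,\rho)$. By \eqref{eq: eta N} we have $\sigma\lambda^{m-j}\ge2$. Hence, on $B(x,\rho)$, Lemmas~\ref{lem: distortion} and~\ref{lem: series} give
\begin{align*}
 \Big|\sum_{k\ge n}\chi d_{j,k}\Big|&\lesssim\sigma_n\lambda_n^{-j}\simeq\rho^jw(x,\rho),\\
 \Big|\nabla^m\sum_{k<n}\chi d_{j,k}\Big|&\lesssim\sum_{k<n}\sigma_k\lambda_k^{m-j}\lesssim\rho^{j-m}w(x,\rho).
\end{align*}
So the Taylor polynomial of the second sum has the required accuracy. Next, the terms of the series for $\nabla^jv_j$ are $\cO(\lambda_k^{-\eta})$. The same splitting bounds the increments of $\nabla^jv_j$ on $B(x,\rho)$ by a constant times $\rho\sum_{k<n}\lambda_k^{1-\eta}+\sum_{k\ge n}\lambda_k^{-\eta}\lesssim\rho^\eta$.
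\end{proof}

\section{Pointwise regularity}
\label{sec: pointwise}

\noindent We now show that Proposition~\ref{prop: upper} is sharp everywhere, unless the bundle is exceptionally smooth. Call $v_1$ \emph{rough} if $E^{cs}$ is not $\rC^\infty$, and call $v_0$ \emph{rough} if $E^s$ is not $\rC^1$.

\begin{theorem}[Exact oscillation]
\label{thm: pointwise}
Let $\varphi^t$ be transitive, let $j\in\{0,1\}$, and assume that $v_j$ is rough. Then, for every compact subset $K$ of a chart, there is $\rho_0>0$ such that
\begin{align*}
 \osc_m(v_j;x,\rho)\simeq\rho^jw(x,\rho)\qquad(x\in K,\ 0<\rho\le\rho_0).
\end{align*}
\end{theorem}

We prove it first along unstable leaves, where the invariance of $E^s$ becomes an affine equation.

\subsection{Oscillation along unstable leaves}

Define continuous functions $\xi_0,\xi_1$ by $E^s=\IR(S+\xi_1e_u+\xi_0X)$. Write $U=k_ue_u+k_sS+k_0X$, where $k_u,k_s,k_0\in\rC^\infty_u$ and $k_u$ does not vanish. Then $1+k_sv_1$ does not vanish either, and
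\begin{align}
\label{eq: xi v}
 \xi_1=\frac{k_uv_1}{1+k_sv_1},\qquad\xi_0=\frac{v_0+k_0v_1}{1+k_sv_1}.
\end{align}

\begin{lemma}
\label{lem: Journe}
If $\xi_j\in\rC^\infty_u$, then $v_j$ is not rough.
\end{lemma}

\begin{proof}
Journ\'e's lemma \cite{Journe} concerns two transverse continuous foliations with uniformly smooth leaves. It states that a function which is uniformly $\rC^{k+\eta}$ along the leaves of both is $\rC^{k+\eta}$. We use the weak stable and the unstable foliation. The functions $v_0$ and $v_1$ are uniformly smooth along weak stable leaves, since such a leaf is swept out by flowing a strong stable curve and $E^s$ is tangent to these curves.

If $\xi_1\in\rC^\infty_u$, then $v_1=\xi_1/(k_u-k_s\xi_1)\in\rC^\infty_u$, so $v_1$ is smooth. If $\xi_0\in\rC^\infty_u$, then $v_0=(1+k_sv_1)\xi_0-k_0v_1$ is uniformly $\rC^{1+\eta}$ along unstable leaves by Proposition~\ref{prop: upper}. So $E^s$ is $\rC^{1+\eta}$.
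\end{proof}

Decompose $D\varphi^tS=a^{(t)}S+b_1^{(t)}e_u+b_0^{(t)}X$, with the vector fields on the right evaluated at the image point. The coefficient $a^{(t)}$ describes the action of $D\varphi^t$ modulo $E^u\oplus\IR X$, so that $a^{(t)}\simeq\sigma^{(t)}$. The invariance of $E^s$ reads
\begin{align}
\label{eq: affine}
 \xi_j=a_j^{(t)}\,\xi_j\circ\varphi^t+c_j^{(t)},\qquad a_j^{(t)}\coloneqq\frac{a^{(t)}}{(\lambda^{(t)})^j},\quad c_j^{(t)}\coloneqq-\frac{b_j^{(t)}}{(\lambda^{(t)})^j}.
\end{align}
For $t\in[0,T]$ these coefficients are bounded in $\rC^\infty_u$, and $a_j^{(t)}$ is bounded from below. Let $\osc^u_l(g;x,\rho)$ be the oscillation $\osc_l$ of $t\mapsto g(\pi^tx)$ on $(-\rho,\rho)$.

\begin{proposition}
\label{prop: leafwise}
Let $\varphi^t$ be transitive and assume that $\xi_j\notin\rC^\infty_u$. Then, for each $l\in\IN$,
\begin{align*}
 \osc^u_l(\xi_j;x,\rho)\gtrsim\rho^jw(x,\rho)\qquad(x\in M,\ 0<\rho\le\varepsilon_0).
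\end{align*}
\end{proposition}

\begin{proof}
Write $\xi=\xi_j$, $a=a_j^{(T)}$ and $c=c_j^{(T)}$. We assume that the estimate fails and show in three steps that $\xi\in\rC^\infty_u$. We will use the inequality
\begin{align}
\label{eq: Landau}
 \sup_I|g^{(i)}|\le\varepsilon\sup_I|g^{(k)}|+C\sup_I|g|\qquad(i<k),
\end{align}
in which $C$ depends only on $\varepsilon$, $k$ and a lower bound for the length of the interval $I$.

\medskip
\noindent\textbf{Step 1: $\xi$ is smooth on some unstable segment.}
By assumption there are points $x_i$, radii $\rho_i$ and polynomials $P_i$ of degree less than $l$ such that, with $\gamma_i(z)\coloneqq\pi^{\rho_iz}x_i$ and $W_i\coloneqq\rho_i^jw(x_i,\rho_i)$,
\begin{align*}
 \sup_{|z|\le1}|\xi\circ\gamma_i(z)-P_i(z)|=o(W_i).
\end{align*}
Let $n=n(x_i,\rho_i)$. Iteration of \eqref{eq: affine} gives
\begin{align*}
 \xi=a_n\,\xi\circ f^n+C_n,\qquad a_n\coloneqq\prod_{r<n}a\circ f^r\simeq\sigma_n\lambda_n^{-j},\qquad C_n\coloneqq\sum_{r<n}a_r\,c\circ f^r .
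\end{align*}
By Lemma~\ref{lem: distortion} we have $a_n\circ\gamma_i\simeq W_i$. Hence
\begin{align*}
 g_i\coloneqq\frac{(P_i-C_n\circ\gamma_i)/W_i}{(a_n\circ\gamma_i)/W_i}\qquad\text{satisfies}\qquad\sup_{|z|\le1}|g_i-\xi\circ f^n\circ\gamma_i|\to0 .
\end{align*}
The denominator is bounded from below, and by Lemma~\ref{lem: derivatives} it is bounded in every $\rC^k[-1,1]$. The numerator is uniformly bounded because $\xi$ is bounded. For $k\ge\max\{l,m\}$, its $k$-th derivative does not involve $P_i$ and is at most a constant times
\begin{align*}
 \frac{\rho_i^k}{W_i}\sum_{r<n}\sigma_r\lambda_r^{k-j}\lesssim\frac{\rho_i^k}{W_i}\,\sigma_n\lambda_n^{k-j}\simeq1 .
\end{align*}
By \eqref{eq: Landau}, the sequence $(g_i)$ is therefore bounded in every $\rC^k[-1,1]$.

Next, $f^n\gamma_i(z)=\pi^{\phi_i(z)}y_i$, where $y_i=f^nx_i$, $\phi_i(0)=0$ and $\phi_i'=\rho_i\lambda_n\circ\gamma_i\simeq1$. The $\phi_i$ are bounded in every $\rC^k[-1,1]$ as well. Along a subsequence, $y_i\to y$, and $g_i\to g$ and $\phi_i\to\phi$ in $\rC^\infty$. In the limit we obtain $\xi(\pi^{\phi(z)}y)=g(z)$ with $\phi'>0$. Thus $\xi$ is smooth on a compact unstable segment $I$ of positive length.

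\medskip
\noindent\textbf{Step 2: Uniform bounds on the forward images of $I$.}
As $\xi\circ f=(\xi-c)/a$, the function $\xi$ is smooth on every $f^nI$. Let $k$ be so large that $a\lambda^k\ge4$ on $M$, and put $K_n\coloneqq\sup_{f^nI}|\partial^k\xi|$. On $f^nI$ we have
\begin{align*}
 (\partial^k\xi)\circ f=(\lambda^{-1}\partial)^k\,\frac{\xi-c}{a}=\frac{\partial^k\xi}{a\lambda^k}+\sum_{i<k}q_i\,\partial^i\xi+q,
\end{align*}
where $q_i$ and $q$ are continuous functions on $M$ that do not depend on $n$. The segment $f^nI$ is at least as long as $I$. So \eqref{eq: Landau} gives $K_{n+1}\le\frac12K_n+C$ with $C$ independent of $n$, and $(K_n)$ is bounded. Using \eqref{eq: Landau} again, and \eqref{eq: affine} for $t\in[0,T]$, we see that each derivative $\partial^k\xi$ is bounded on $\varphi^tI$ uniformly in $t\ge0$.

\medskip
\noindent\textbf{Step 3: Conclusion.}
By transitivity, the points whose $\omega$-limit set is $M$ are dense. They form a union of weak stable leaves, and these leaves are transverse to $I$. Hence the interior of $I$ contains such a point $y'$. Given $x\in M$, choose $t_i\to\infty$ with $\varphi^{t_i}y'\to x$. For large $i$, the segment $\varphi^{t_i}I$ contains the unstable segment of radius $1$ around $\varphi^{t_i}y'$. By Step~2 and the Arzel\`a--Ascoli theorem, $t\mapsto\xi(\pi^tx)$ is smooth on $[-1,1]$, with bounds independent of $x$. Since $\xi$ is continuous, \eqref{eq: Landau} shows that all $\partial^k\xi$ are continuous.
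\end{proof}

\subsection{Oscillation on balls}

The unstable leaves are curved and the relation \eqref{eq: xi v} is nonlinear. We compensate for both by raising the degree of the polynomials, which Proposition~\ref{prop: leafwise} allows.

\begin{proof}[Proof of Theorem~\ref{thm: pointwise}]
The upper bound is Proposition~\ref{prop: upper}. For the lower bound, let $P_0$ and $P_1$ be best uniform approximations of degree less than $m$ to $v_0$ and $v_1$ on $B(x,\rho)$. By Proposition~\ref{prop: upper} and \eqref{eq: doubling}, we have $|P_i-v_i(x)|\lesssim\rho^\eta$ on this ball. Markov's inequality bounds the derivatives of $P_i$ of order $1\le k<m$ by $C\rho^{\eta-k}$, and the higher ones vanish. With $\delta\coloneqq\eta/m$, all derivatives of order $k\ge1$ are thus $\lesssim\rho^{-k(1-\delta)}$.

Fix $c\in(0,1)$ such that $\pi^tx\in B(x,\rho)$ for $|t|\le c\rho$. Let $\tilde\xi_j(t)$ be the value at $\pi^tx$ of the expression \eqref{eq: xi v} with $P_0,P_1$ in place of $v_0,v_1$. For small $\rho$ the denominator stays away from zero. Since $|v_1-P_1|\lesssim\rho w(x,\rho)$, we have for both values of $j$
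\begin{align*}
 |\xi_j(\pi^tx)-\tilde\xi_j(t)|\lesssim\osc_m(v_j;x,\rho)+\rho^{j+1}w(x,\rho)\qquad(|t|\le c\rho).
\end{align*}
Choose $l$ with $l\delta\ge N+2$. The chain rule gives $|\tilde\xi_j^{(l)}|\lesssim\rho^{-l(1-\delta)}$. So $\tilde\xi_j$ differs from its Taylor polynomial of degree $l-1$ by at most $C\rho^{l\delta}\lesssim\rho^{j+1}w(x,\rho)$. By Lemma~\ref{lem: Journe} we may apply Proposition~\ref{prop: leafwise}, and with \eqref{eq: doubling} we get
\begin{align*}
 \rho^jw(x,\rho)\lesssim\osc^u_l(\xi_j;x,c\rho)\lesssim\osc_m(v_j;x,\rho)+\rho^{j+1}w(x,\rho).
\end{align*}
For small $\rho$, the last term is absorbed on the left.
\end{proof}

\begin{remark}
If $v_j$ is rough, then Theorem~\ref{thm: pointwise} gives its pointwise H\"older exponent at every $x\in M$, namely
\begin{align*}
 \liminf_{\rho\to0}\frac{\log\osc_m(v_j;x,\rho)}{\log\rho}=j+\liminf_{t\to\infty}\frac{-\log\sigma^{(t)}(x)}{\log\lambda^{(t)}(x)} .
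\end{align*}
\end{remark}

\section{Besov regularity and rigidity}
\label{sec: Besov}

\noindent It remains to integrate the pointwise estimates. The outcome is the following classification, with $\kappa$ as in \eqref{eq: kappa}.

\begin{theorem}[Exact Besov regularity]
\label{thm: Besov}
Let $\varphi^t$ be a transitive $\rC^\infty$ Anosov flow on a closed three-manifold $M$. Let $1\le p\le\infty$, $0<q\le\infty$ and $\beta>0$, and let $V\subset M$ be open and non-empty.
\begin{enumerate}
 \item If $E^{cs}$ is not $\rC^\infty$, then $E^{cs}$ belongs to $\rB^\beta_{p,q}$ on $V$ if and only if $\beta<1+\kappa(p)$, or $\beta=1+\kappa(p)$ and $q=\infty$.
 \item If $E^s$ is not $\rC^1$, then $E^s$ belongs to $\rB^\beta_{p,q}$ on $V$ if and only if $\beta<\kappa(p)$, or $\beta=\kappa(p)$ and $q=\infty$.
\end{enumerate}
\end{theorem}

Throughout this section the flow is transitive, unless we say otherwise.

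\subsection{The critical exponent}

Let $\ell_u$ and $-\ell_s$ be the derivatives of $\log\lambda^{(t)}$ and $\log\sigma^{(t)}$ at $t=0$. They are H\"older continuous, and $\chi_u(\mu)=\int\ell_u\dd\mu$, $\chi_s(\mu)=\int\ell_s\dd\mu$. These integrals lie between two positive constants, so $\kappa(\infty)>0$.

\begin{lemma}
\label{lem: kappa}
We have $\kappa(1)=1$. If the flow is conservative, then $\kappa\equiv1$. If it is dissipative, then $\kappa(\infty)<1$ and
\begin{align*}
 \max\Big\{\frac1p,\kappa(\infty)\Big\}<\kappa(p)<1\qquad(1<p<\infty).
\end{align*}
\end{lemma}

\begin{proof}
The quotient in \eqref{eq: kappa} equals
\begin{align*}
 \frac1p+\Big(1-\frac1p\Big)\frac{\chi_s(\mu)}{\chi_u(\mu)}+\frac1p\cdot\frac{\chi_s(\mu)-h(\mu)}{\chi_u(\mu)} .
\end{align*}
Ruelle's inequality gives $h\le\min\{\chi_s,\chi_u\}$. The SRB measure $\mu^-$ of the reversed flow satisfies $h(\mu^-)=\chi_s(\mu^-)$. Hence
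\begin{align*}
 \frac1p+\Big(1-\frac1p\Big)\kappa(\infty)\le\kappa(p)\le\frac1p+\Big(1-\frac1p\Big)\frac{\chi_s(\mu^-)}{\chi_u(\mu^-)} .
\end{align*}
The last quotient is at most $1$. It equals $1$ only if $\mu^-$ is also the SRB measure of $\varphi^t$, which happens only for conservative flows \cite{LS}. For those, $\chi_s=\chi_u$ for all $\mu$. All claims follow.
\end{proof}

\begin{lemma}
\label{lem: moments}
For $1\le p\le\infty$, every non-empty open set $V\subset M$ and small $\rho$,
\begin{align*}
 \|w(\cdot,\rho)\|_{\rL^p(V)}\simeq\rho^{\kappa(p)} .
\end{align*}
\end{lemma}

\begin{proof}
\textbf{Case 1: $p<\infty$.}
Put $\tau\coloneqq p\kappa(p)$. By \eqref{eq: kappa} and the variational principle, the H\"older potential $(\tau-1)\ell_u-p\ell_s$ has pressure zero. Let $\mu_p$ be its equilibrium state. For a small $\varepsilon>0$, consider the Bowen balls
\begin{align*}
 B_n(x)\coloneqq\{y:d(\varphi^tx,\varphi^ty)<\varepsilon\text{ for }0\le t\le nT\}.
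\end{align*}
We use three standard facts \cites{BR,Franco,FH}, namely bounded distortion, the volume lemma and the Gibbs property. They state that $\lambda_n(y)\simeq\lambda_n(x)$ for $y\in B_n(x)$, and that
\begin{align*}
 |B_n(x)|\simeq\lambda_n(x)^{-1},\qquad\mu_p(B_n(x))\simeq\lambda_n(x)^{\tau-1}\sigma_n(x)^p .
\end{align*}
In particular, $\mu_p$ has full support, and $w(x,\rho)^p\simeq\rho^{\tau-1}\mu_p(B_{n(x,\rho)}(x))$. By Tonelli's theorem,
\begin{align*}
 \int_Vw(x,\rho)^p\dd x\simeq\rho^{\tau-1}\int_M|V\cap D_y|\dd\mu_p(y),\qquad D_y\coloneqq\{x:y\in B_{n(x,\rho)}(x)\}.
\end{align*}
We claim that, for a large constant $k$,
\begin{align*}
 B_{n(y,\rho)+k}(y)\subset D_y\subset B_{n(y,\rho)-k}(y).
\end{align*}
Indeed, if $x\in D_y$, then $\lambda_{n(x,\rho)}(y)\simeq1/\rho$, so that $n(x,\rho)\ge n(y,\rho)-k$. If $x\in B_{n'}(y)$ with $n'=n(y,\rho)+k$, then $\rho\lambda_{n'}(x)\gtrsim2^k$, so that $n(x,\rho)<n'$ and $x\in D_y$.

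Therefore $|D_y|\simeq\rho$. Moreover, $D_y\subset V$ whenever $B(y,\varepsilon)\subset V$. If $\varepsilon$ was chosen small enough, then these points $y$ form a set of positive $\mu_p$-measure. So the integral is comparable to $\rho^\tau$.

\medskip
\noindent\textbf{Case 2: $p=\infty$.}
Let $\kappa=\kappa(\infty)$ and $\psi\coloneqq\ell_s-\kappa\ell_u$. The minimum of $\int\psi\dd\mu$ over invariant probability measures is zero, and it is attained at some $\mu_\infty$. The sub-action theorem for transitive Anosov flows \cites{LT,PS} provides a H\"older function $H$ with
\begin{align*}
 \int_0^t\psi\circ\varphi^r\dd r-H\circ\varphi^t+H\ge0\qquad(t\ge0).
\end{align*}
Hence $\sigma_n\lambda_n^\kappa\lesssim1$, that is, $w\lesssim\rho^\kappa$. The continuous function on the left has $\mu_\infty$-integral zero, so it vanishes on $\supp\mu_\infty$. Thus $\sigma_n(y)\lambda_n(y)^\kappa\simeq1$ for $y\in\supp\mu_\infty$ and all $n$. The weak stable leaf of such a point $y$ is dense, so it contains a point $x\in V$. As the rates are H\"older continuous, also $\sigma_n(x)\lambda_n(x)^\kappa\simeq1$ for all $n$. By Lemma~\ref{lem: distortion}, we conclude that $w(\cdot,\rho)\gtrsim\rho^\kappa$ on $B(x,\rho)$.
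\end{proof}

\subsection{Suprema over Whitney boxes}

Let $\phi\in\rC_c^\infty(\IR^3)$ be supported in the unit ball with $\int\phi=1$. Put $\Phi\coloneqq\Delta^{m/2}\phi$ and $\Phi_t\coloneqq t^{-3}\Phi(\cdot/t)$. The moments of $\Phi$ of order less than $m$ vanish, and its Fourier transform has no zeros in a punctured neighborhood of the origin. For $0<\theta<1$ define
\begin{align*}
 G_\theta g(x,\rho)\coloneqq\sup\big\{|\Phi_t\ast g(y)|:\theta\rho<t<\rho,\ |y-x|<\rho\big\}.
\end{align*}
By \cite[Thm.~2.2 and Prop.~3.7]{ABH}, applied with inner exponent $r=\infty$, we have for $\beta<m$
\begin{align*}
 \|g\|_{\dot{\rB}^\beta_{p,q}}\simeq\Big\|\rho^{-\beta}\|G_\theta g(\cdot,\rho)\|_{\rL^p}\Big\|_{\rL^q((0,\infty),\mathrm d\rho/\rho)} .
\end{align*}
Suppose that $g$ is bounded with compact support, $p\ge1$ and $0<\beta<m$. Then $\|G_\theta g(\cdot,\rho)\|_{\rL^p}$ is bounded in $\rho$, and $\rB^\beta_{p,q}=\rL^p\cap\dot{\rB}^\beta_{p,q}$. Hence, for any $\rho_1>0$,
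\begin{align}
\label{eq: Whitney}
 g\in\rB^\beta_{p,q}\quad\Longleftrightarrow\quad\rho^{-\beta}\|G_\theta g(\cdot,\rho)\|_{\rL^p}\in\rL^q\Big((0,\rho_1),\frac{\mathrm d\rho}\rho\Big).
\end{align}

\begin{proposition}
\label{prop: Whitney}
Let $j\in\{0,1\}$ and $1\le p\le\infty$, let $\chi$ be a smooth cutoff function in a chart, and put $g\coloneqq\chi v_j$. Then, for every $\theta$ and small $\rho$,
\begin{align*}
 \|G_\theta g(\cdot,\rho)\|_{\rL^p}\lesssim\rho^{j+\kappa(p)} .
\end{align*}
If $v_j$ is rough and $\chi=1$ on some open ball, then the reverse inequality holds for some $\theta$.
\end{proposition}

\begin{proof}
Convolution with $\Phi_t$ annihilates polynomials of degree less than $m$. Therefore $G_\theta g(x,\rho)\lesssim\osc_m(g;x,2\rho)$, and this vanishes unless $x$ is within $2\rho$ of $\supp\chi$. The upper bound follows from Proposition~\ref{prop: upper} and Lemma~\ref{lem: moments}.

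Now let $v_j$ be rough, and let $K$ be a closed ball in the interior of $\{\chi=1\}$. By Lemma~\ref{lem: moments}, it suffices to find $\theta$ such that $G_\theta g(x,\rho)\gtrsim\rho^jw(x,\rho)$ for $x\in K$ and small $\rho$. Suppose that there is none. Then there are $\theta_i\to0$, $\rho_i\to0$ and $x_i\in K$ with
\begin{align*}
 G_{\theta_i}g(x_i,\rho_i)=o(W_i),\qquad W_i\coloneqq\rho_i^jw(x_i,\rho_i).
\end{align*}
Let $P_i$ be a best approximation of degree less than $m$ to $g$ on $B(x_i,2\rho_i)$, and put $g_i(z)\coloneqq(g-P_i)(x_i+\rho_iz)/W_i$ for $|z|<2$. These functions are uniformly bounded. Theorem~\ref{thm: pointwise} and Lemma~\ref{lem: distortion} give
\begin{align}
\label{eq: blowup}
 \delta^{N+1}\lesssim\osc_m(g_i;z,\delta)\lesssim\delta^\eta\qquad(|z|\le1,\ 0<\delta\le1).
\end{align}
Compare the best approximations to $g_i$ on the balls $B(z,2^{-k})$ for consecutive $k$ by Markov's inequality. This shows that their gradients on these balls are $\lesssim2^{k(1-\eta)}$, so the $g_i$ are uniformly $\eta$-H\"older continuous on $B(0,1)$. A subsequence converges uniformly there to a function $g_\infty$, which still satisfies \eqref{eq: blowup} at $z=0$.

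On the other hand, $\Phi_t\ast g_\infty=0$ on $B(0,\frac12)$ for all $t<\frac12$. This means that $\phi_t\ast\Delta^{m/2}g_\infty=0$ there. Letting $t\to0$, we find that $g_\infty$ is polyharmonic, hence smooth, near the origin. Thus $\osc_m(g_\infty;0,\delta)=O(\delta^m)$. Since $m\ge N+2$, this contradicts \eqref{eq: blowup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Besov}]
Let $\beta<m$. By \eqref{eq: Whitney} and Proposition~\ref{prop: Whitney}, the function $v_j$ belongs to $\rB^\beta_{p,q}$ on $V$ if
\begin{align*}
 \rho^{j+\kappa(p)-\beta}\in\rL^q\Big((0,1),\frac{\mathrm d\rho}\rho\Big),
\end{align*}
and for rough $v_j$ this condition is also necessary. It holds precisely if $\beta<j+\kappa(p)$, or $\beta=j+\kappa(p)$ and $q=\infty$. As $j+\kappa(p)\le2<m$, the values $\beta\ge m$ are excluded by the nesting of Besov spaces. Taking $j=1$ gives (1). Taking $j=0$ gives (2), because the condition for $j=0$ implies the one for $j=1$.
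\end{proof}

\subsection{Rigidity}

\begin{corollary}[Sharp rigidity thresholds]
\label{cor: rigidity}
Let $\varphi^t$ be a transitive $\rC^\infty$ Anosov flow on a closed three-manifold $M$, and let $V\subset M$ be open and non-empty.
\begin{enumerate}
 \item Let $1<p<\infty$. Then $E^{cs}\in\rH^{\beta,p}$ for all $\beta<1+\kappa(p)$. If $E^{cs}$ belongs to $\rH^{1+\kappa(p),p}$ on $V$, then it is $\rC^\infty$ on $M$.
 \item We have $E^{cs}\in\rB^2_{1,\infty}$. If $E^{cs}$ belongs to $\rW^{2,1}$ on $V$, then it is $\rC^\infty$ on $M$.
 \item We have $E^s\in\rB^1_{1,\infty}$. If $E^s$ belongs to $\rW^{1,1}$ on $V$, then it is $\rC^1$ on $M$.
 \item If $E^s\oplus E^u$ belongs to $\rW^{1,1}$ on $V$, then the flow is contact or a suspension with constant roof.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Theorem~\ref{thm: Besov} and the embeddings $\rB^\beta_{p,1}\subset\rH^{\beta,p}\subset\rB^\beta_{p,\max\{p,2\}}$. The first assertions of (2) and (3) follow from the same theorem, since $\kappa(1)=1$.

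For the second assertions, let $k=j+1$ and suppose that $g=\chi v_j\in\rW^{k,1}$, where $\chi=1$ on a ball in $V$. The kernel $\Phi$ is a sum of $k$-th derivatives of test functions supported in the unit ball. Hence $|\Phi_t\ast g(y)|\lesssim t^{k-3}\int_{B(y,t)}|\nabla^kg|$, and
\begin{align*}
 \|G_\theta g(\cdot,\rho)\|_{\rL^1}\lesssim\rho^k\|g\|_{\rW^{k,1}} .
\end{align*}
For a test function the left-hand side is $O(\rho^m)$. By density it is $o(\rho^k)$ for $g$. So $v_j$ is not rough, by Proposition~\ref{prop: Whitney} with $p=1$.

For (4), let $\alpha$ be the invariant one-form with $\alpha(X)=1$ and kernel $E^s\oplus E^u$. Then $v_0=-\alpha(S)-v_1\alpha(U)$ belongs to $\rW^{1,1}$ on $V$, because $v_1$ is $\rC^1$. By (3) and time reversal, $E^s$, $E^u$ and $\alpha$ are $\rC^1$. If $\alpha\wedge\mathrm d\alpha$ vanishes identically, then $E^s\oplus E^u$ is integrable and the flow is a suspension with constant roof \cite{Plante}. Otherwise $|\alpha\wedge\mathrm d\alpha|$ is a non-zero absolutely continuous invariant measure, so the flow is conservative \cite{LS}. By \cite{FoH}, a conservative flow with Lipschitz $E^s\oplus E^u$ is contact or a suspension with constant roof.
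\end{proof}

\begin{remark}
In (2) it is not enough that the second derivatives are measures. Consider a closed convex projective surface $\Omega/\Gamma$ of negative Euler characteristic for which $\Omega$ is not an ellipse. Motion along projective lines at a smooth speed is a smooth transitive Anosov flow \cites{Benoist,MP}. A weak stable leaf consists of the pointed lines directed to one point of $\partial\Omega$, so $E^{cs}$ has the regularity of $\partial\Omega$. This curve is convex and $\rC^1$, but not $\rC^2$ \cite{Benoist}.
\end{remark}

\begin{remark}
The first assertions of (2) and (3) do not require transitivity. Indeed, on $M_n\coloneqq\{x:n(x,\rho)=n\}$ we have $w(\cdot,\rho)\simeq\rho J_n$. If $y\in f^nM_n$, then $\lambda_n(f^{-n}y)\simeq1/\rho$, and this quantity at least doubles from $n$ to $n+1$. So the sets $f^nM_n$ have bounded overlap, and $\|w(\cdot,\rho)\|_{\rL^1}\simeq\rho\sum_n|f^nM_n|\lesssim\rho$. This replaces Lemma~\ref{lem: moments} in the upper bound of Proposition~\ref{prop: Whitney}.
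\end{remark}

\begin{remark}
By suspension, Theorem~\ref{thm: Besov}\,(1) and Corollary~\ref{cor: rigidity}\,(1), (2) also describe the stable line field of every $\rC^\infty$ Anosov diffeomorphism of the two-torus.
\end{remark}

\end{document}
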